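\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}

\title{Fully Dynamic Approximate Maximum Matching and Minimum Vertex Cover
in Constant Worst Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a small vertex cover and a large (fractional) matching can be
maintained in an $n$-node graph under edge insertions and deletions.
Bhattacharya, Henzinger and Nanongkai [SODA 2017] gave a deterministic
$(2+\epsilon)$-approximation with $O(\log^3 n)$ worst case update time. The best
bound since then is $O(\log n/\epsilon^2)$, due to Solomon, Uzrad and Zhang
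[FOCS 2024]. Constant update time has been known only in the amortised sense, where
Bhattacharya and Kulkarni [SODA 2019] obtained $O(1/\epsilon^2)$.

We give a deterministic $(2+\epsilon)$-approximation with $O(1/\epsilon)$
\emph{worst case} update time. The algorithm extends to weighted set cover with
frequency $f$. There it maintains a $(1+\epsilon)f$-approximation in
$O(f^7/\epsilon^2)$ worst case time, independently of the size of the instance and
of the costs. With randomisation, it also yields an integral matching that is
$(2+\epsilon)$-approximate in expectation, in $O(1/\epsilon^4)$ worst case time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A vertex cover of a graph is a set of nodes that touches every edge, and a matching
is a set of pairwise disjoint edges. We want to keep a nearly minimum vertex cover
and a nearly maximum matching, or fractional matching,\footnote{A fractional matching
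puts nonnegative weights on the edges, with total at most $1$ at each node. Its size,
the sum of all the weights, is a lower bound on the size of every vertex cover.}
while edges are inserted and deleted one at a time. The time spent on one such
operation is the \emph{update time}. We write $n$ for the number of nodes and $m$ for
an upper bound on the number of edges present at any time. Under the Unique Games
Conjecture, vertex cover has no polynomial time
$(2-\epsilon)$-approximation~\cite{KR08}. The natural goal is therefore a ratio close
to $2$ with constant update time.

This goal has been reached for \emph{amortised} update time. Following Onak and
Rubinfeld~\cite{OR10} and Baswana, Gupta and Sen~\cite{BGS11}, Solomon~\cite{Sol16}
gave a randomised $2$-approximation with constant amortised time. Among deterministic
algorithms, Bhattacharya, Henzinger and Italiano~\cite{BHI15} obtained ratio
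$2+\epsilon$ in $O(\log n/\epsilon^2)$ time. A large constant ratio in constant time
followed~\cite{BCH17,GKKP17}, and then Bhattacharya and Kulkarni~\cite{BK19} obtained
ratio $2+\epsilon$ in $O(1/\epsilon^2)$ time. These bounds allow an individual update
to be very slow.

The known \emph{worst case} bounds all grow with $n$. Bhattacharya, Henzinger and
Nanongkai~\cite{BHN17} maintain a $(2+\epsilon)$-approximate vertex cover and
fractional matching in $O(\log^3 n)$ time for constant $\epsilon$. Later improvements
came from dynamic set cover. This is vertex cover in a hypergraph whose edges (the
elements) have at most $f$ endpoints and whose nodes (the sets) have costs in $[1,C]$.
For ratio $(1+\epsilon)f$, Bhattacharya, Henzinger, Nanongkai and Wu~\cite{BHNW21}
obtained worst case time $O(f\log^2(Cm)/\epsilon^3)$, and Solomon, Uzrad and
Zhang~\cite{SUZ24} obtained $O(f\log m/\epsilon^2)$. In graphs the latter bound is
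$O(\log n/\epsilon^2)$. More recent work~\cite{BCP26,SU26,PS26} also bounds the worst
case \emph{recourse}, that is, the number of changes to the cover per update. Integral
$(2+\epsilon)$-approximate matchings can be maintained in polylogarithmic worst case
time~\cite{ACCSW18,CS18,Kis22}. We know of no earlier algorithm for any of these
problems in general graphs, even a randomised one, with a constant ratio and
$o(\log n)$ worst case update time.

\paragraph{Our result.} We remove the dependence on $n$. As usual, we work on a word
RAM and start from an empty graph. Section~\ref{sec:prelim} gives the details of the
model.

\begin{theorem}
\label{th:intro}
Let $0<\epsilon<1$.
\begin{enumerate}
\item[(a)] In a dynamic graph, a vertex cover and a fractional matching whose sizes
differ by a factor of at most $2+\epsilon$ can be maintained deterministically in
$O(1/\epsilon)$ worst case update time.
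\item[(b)] In a dynamic hypergraph with node costs and edges of size at most $f$, a
$(1+\epsilon)f$-approximate minimum cost vertex cover can be maintained
deterministically in $O(f^7/\epsilon^2)$ worst case update time.
\item[(c)] In a dynamic graph, an integral matching whose expected size is at least
$1/(2+\epsilon)$ times the maximum can be maintained against an oblivious adversary
in $O(1/\epsilon^4)$ worst case update time.
\end{enumerate}
\end{theorem}

Part (a) improves the worst case bounds of~\cite{BHN17,BHNW21,SUZ24}, and also the
amortised bound of~\cite{BK19}. Part (b) improves on~\cite{SUZ24} when
$f=o(\log^{1/6}m)$, and in particular for weighted vertex cover. Its bound does not
involve $C$, whereas even the amortised bounds of~\cite{BHNW21,BSZ25} contain a
$\log C$ term. Our solutions are stored explicitly, so the recourse is at most the
update time. Paul and Solomon~\cite{PS26} list as open an $O(f)$-approximation with
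constant worst case recourse for arbitrary costs. Part (b) gives one for every fixed
$f$, although its recourse grows with $f$.

\section{An overview of the algorithm}
\label{sec:overview}

This section is informal, and for the most part considers graphs with unit costs. The
update time in~\cite{BHN17} is a product of three logarithmic factors. An update
starts a chain of $O(\log n)$ repairs, a repair may make $O(\log n)$ failed attempts,
and an attempt uses balanced search trees. The third factor is a matter of data
structures. We explain how to remove the other two.

\paragraph{Owners and ceilings.} As in~\cite{BHI15,BHN17}, the edge weights are powers
of a constant $\beta$. We cap them at $\Theta(\epsilon)$. The edges at the cap form a
graph of bounded degree, which is easy to handle separately. Every other edge is
\emph{owned} by one of its endpoints, and the owners go into the cover. An owner $v$
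has a \emph{ceiling} $\lambda_v$. No edge at $v$ is heavier than $\lambda_v$, and the
edges owned by $v$ weigh $\lambda_v$ or $\lambda_v/\beta$. Allowing two adjacent
weights is the idea behind the shadow-levels of~\cite{BHN17}. The structure is also an
approximate form of the bottleneck condition for max-min fair rates~\cite{BG92}.

\paragraph{Example: A star.} Let the centre $v$ of a large star own all its edges. A
new edge gets weight about $\lambda_v/\beta$. If this overloads $v$, then $v$
\emph{cuts} one heaviest edge by a factor $\beta$. If deletions leave $v$ with unused
capacity $3\lambda_v$, then $v$ \emph{lifts} one lightest edge by a factor $\beta$.
The ceiling changes only when all the edges already have the appropriate weight. In
general, we call the unused capacity of an owner $v$, measured in units of
$\lambda_v$, its \emph{debt}. A deletion creates $O(1)$ debt.

\paragraph{Cascades.} Suppose that $v$ lifts an edge $(u,v)$ to weight $\lambda$. We
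let this overload $u$ only if $u$ has an edge of weight at least $\beta\lambda$. One
cut of such an edge makes room for about $\beta$ lifts, and creates $O(1)$ debt
elsewhere. Thus a lift repays one unit of debt and, on average, creates only
$O(1/\beta)$ units. A similar geometric decay underlies the amortised analysis
of~\cite{BK19}.

\paragraph{Failures.} If $u$ is nearly full and has no such heavy edge, or if its
ceiling is too low, then the lift \emph{fails} and $v$ gives the edge to $u$. This
resembles the ``undo'' step of~\cite{BHN17}. We count a failure as progress by
forgiving $v$ an amount of unused capacity equal to $\Theta(\epsilon)$ times the weight
of the edge. The amount forgiven is at all times $O(\epsilon)$ times the current load
of $v$, so it cannot pile up as the ceiling of $v$ moves through many scales. The
transfer creates no debt at $u$. Hence $O(1/\epsilon)$ failures repay one unit of debt.

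\paragraph{From amortised to worst case.} We never follow a cascade to its end. Each
update repays a constant amount of debt and leaves the rest. Apart from debt, the
analysis stores only $O(1)$ potential at each nearly full node. So the total debt stays
within a constant factor of the optimum, and each unit of it stands for $O(\epsilon)$
unused capacity. Unlike in~\cite{BHN17}, an individual owner may be far from full. The
owners are nearly full on average, which suffices, as in~\cite{BHN19}.

With costs, units of debt at different ceilings can have very different values. We
therefore serve the largest ceiling first, and keep one potential for every threshold
$\theta$. The closest earlier scheme is that of Paul and Solomon~\cite{PS26}. They also
use a constant budget, a maximum priority rule and a potential for each cutoff, to
maintain a greedy $O(\log m)$-approximate set cover in $O(f\log m)$ time.

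\section{Preliminaries}
\label{sec:prelim}

Let $G=(V,E)$ be a hypergraph in which every edge is a nonempty set of at most $f$
nodes, where $f\ge2$. Parallel edges are allowed, but a \emph{graph} is always simple.
Each node $v$ has an integer cost $c_v\in[1,C]$. Initially $E=\emptyset$. We use a word
RAM with words of $\Omega(\log(nmCf/\epsilon))$ bits. An edge to be deleted is
specified by a pointer to its record. In a graph, an adjacency matrix supplies this
pointer in constant time. We write $a^+=\max(a,0)$.

Fix a power of two $\eta\le1/4$, and let
\begin{equation}
\label{eq:param}
\beta=\text{the least power of two that is at least }16f^2,
\qquad \delta=\frac{\eta}{16f}.
\end{equation}
A \emph{scale} is a number $\beta^i$ with $i\in\mathbb Z$. The \emph{cap} $\kappa_e$ of
an edge $e$ is the largest scale not exceeding $\delta\min_{v\in e}c_v$. Given edge
weights $w(e)$, we define the \emph{load} and the \emph{slack} of a node $v$, and the
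total load, by
\[
W_v=\sum_{e\ni v}w(e),\qquad s_v=c_v-W_v,\qquad T=\sum_{v\in V}W_v .
\]
An edge is \emph{capped} if $w(e)=\kappa_e$. If no slack is negative, then
$\sum_e w(e)$ is at most the cost of any vertex cover. We maintain the following
structure.

\begin{definition}
\label{def:tight}
An \emph{$\eta$-tight assignment} consists of edge weights and owners with the
following properties.
\begin{enumerate}
\item Every weight $w(e)$ is a scale and is at most $\kappa_e$. A capped edge has no
owner. Every other edge is owned by exactly one of its endpoints.
\item Every node $v$ has $s_v\ge0$.
\item The set $S$ of nodes that own at least one edge satisfies
$\sum_{v\in S}s_v\le3\eta T$.
\end{enumerate}
\end{definition}

In the next three lemmas, suppose that a deterministic algorithm maintains an
$\eta$-tight assignment in worst case time $\tau=\tau(f,\eta)$, and changes $O(f^2)$
weights per update.

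\begin{lemma}
\label{lm:graph}
In a graph with unit costs, we can maintain a vertex cover and a fractional matching
whose sizes differ by a factor of at most $2+7\eta$, in $O(\tau+1/\eta)$ worst case
time.
\end{lemma}

\begin{proof}
We add residual weights on the capped edges, as in~\cite{BHN17}. All edges have the
same cap $\kappa=\Theta(\eta)$, and $\kappa\le\eta/32$. Each node meets at most
$1/\kappa$ capped edges. Let $b_v=\lfloor s_v/\kappa\rfloor$. We keep integers
$k(e)\ge0$, equal to zero on uncapped edges, with $\sum_{e\ni v}k(e)\le b_v$ for all
$v$. A node is \emph{saturated} if equality holds. We ensure that every capped edge has
a saturated endpoint.

An update changes $O(1)$ weights, each by at most $\kappa$. So it changes $O(1)$ values
$b_v$, each by $O(1)$. We first reset $k(e)$ to zero on the edges that were deleted or
became uncapped. We then restore the inequalities by $O(1)$ unit decrements, finding
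each by a scan of the capped edges at a node. Let $U$ be the set of endpoints of the
edges that were inserted or deleted, or whose value of $w$ or $k$ changed. Then
$|U|=O(1)$. For each capped edge $e$ that meets $U$, we increase $k(e)$ by the smaller
of the remaining capacities of its endpoints, which leaves one of them saturated. A
capped edge that avoids $U$ keeps its saturated endpoint. All this takes $O(1/\kappa)$
time.

The weights $x(e)=w(e)+\kappa k(e)$ form a fractional matching. Let $|x|$ be its size
and $X_v$ its load at $v$. The set $S^*$ consisting of $S$ and the saturated nodes is a
vertex cover. A saturated node has $1-X_v<\kappa$, and every node has $1-X_v\le s_v$.
Since $T\le2|x|$,
\[
|S^*|=\sum_{v\in S^*}X_v+\sum_{v\in S^*}(1-X_v)\le2|x|+6\eta|x|+\kappa|S^*| .
\]
As $\kappa\le\eta/32$, this gives $|S^*|\le(2+7\eta)|x|$.
\end{proof}

\begin{lemma}
\label{lm:hyper}
In a hypergraph with costs, we can maintain a $(1+3\eta)f$-approximate minimum cost
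vertex cover in $O(\tau f^3/\eta)$ worst case time.
\end{lemma}

\begin{proof}
Replace each edge $e$ by $R=\beta/\delta=O(f^3/\eta)$ parallel copies, inserted or
deleted one at a time. This does not change the vertex covers. We have
$R\kappa_e>\min_{v\in e}c_v$, so by condition (2) some copy of $e$ is uncapped and has
an owner. Hence $S$ is a vertex cover. Its cost is
$\sum_{v\in S}(W_v+s_v)\le(1+3\eta)T\le(1+3\eta)f\sum_e w(e)$.
\end{proof}

\begin{lemma}
\label{lm:round}
Let $\eta=\rho^2$, where $\rho\le1/32$ is a power of two. In a graph, we can maintain a
matching whose expected size is at least $(1-17\rho)/2$ times the maximum, against an
oblivious adversary, in $O(\tau+1/\rho^4)$ worst case time.
\end{lemma}

Lemma~\ref{lm:round} is proved in Section~\ref{sec:round}. Our main technical result
supplies the algorithm that the three lemmas assume.

\begin{theorem}
\label{th:main}
An $\eta$-tight assignment can be maintained deterministically in $O(f^4/\eta)$ worst
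case update time, with $O(f^2)$ weight changes per update.
\end{theorem}

Parts (a) and (b) of Theorem~\ref{th:intro} follow from Lemmas~\ref{lm:graph}
and~\ref{lm:hyper}, with $\eta$ the largest power of two not exceeding $\epsilon/7$.
Part (c) follows from Lemma~\ref{lm:round}, with $\rho$ the largest power of two not
exceeding $\epsilon/51$. We now turn to Theorem~\ref{th:main}.

\subsection{Ceilings.}

Let $h_v$ be the largest weight of an edge at $v$, with $h_v=0$ if $v$ is isolated.
Each node $v$ stores a \emph{ceiling} $\lambda_v$, initially $\infty$. The following
invariants hold before and after each subroutine of Section~\ref{sec:sub}.

\begin{invariant}
\label{inv:edge}
Every weight $w(e)$ is a scale and is at most $\kappa_e$. In particular
$h_v\le\delta c_v$ for all $v$. A capped edge has no owner.
\end{invariant}

\begin{invariant}
\label{inv:ceil}
For every node $v$, the ceiling $\lambda_v$ is either $\infty$ or a scale not exceeding
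$\delta c_v$. Moreover $h_v\le\lambda_v$, and every edge owned by $v$ has weight at
least $\lambda_v/\beta$.
\end{invariant}

\begin{invariant}
\label{inv:slack}
Every node $v$ has $s_v\ge-h_v/\beta$.
\end{invariant}

The ceiling of $v$ is \emph{exact} if it equals $\beta$ times the least weight of an
edge owned by $v$, where the minimum of the empty set is $\infty$. The state of the
algorithm is \emph{settled} if the invariants hold, conditions (1) and (2) of
Definition~\ref{def:tight} hold, and all ceilings are exact.

The \emph{tolerance} of a node $u$ is
\begin{equation}
\label{eq:tol}
t_u=\min\bigl\{\lambda_u,\ \max\{h_u/\beta,\ s_u/2\}\bigr\}.
\end{equation}
It is positive, because $h_u>0$ or $s_u=c_u$. We say that $u$ \emph{blocks} a scale
$\lambda$ if $\lambda>t_u$. Since $h_u$ is a scale or zero,
\begin{equation}
\label{eq:block}
u\text{ blocks }\lambda\iff
\lambda_u<\lambda\ \text{ or }\ (h_u\le\lambda\text{ and }s_u<2\lambda).
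\end{equation}

\subsection{Dirty nodes.}

Let $F_v$ be the total weight of the edges at $v$ that are \emph{not} owned by $v$ and
are \emph{strictly} lighter than $\lambda_v$. Thus $0\le F_v\le W_v$. The
\emph{discounted slack} and the \emph{debt} of $v$ are
\begin{equation}
\label{eq:debt}
\sigma_v=s_v-\eta F_v,\qquad D_v=\Bigl(\frac{\sigma_v}{\lambda_v}-2\Bigr)^+ ,
\end{equation}
with $D_v=0$ when $\lambda_v=\infty$. The node $v$ is \emph{dirty} if $D_v\ge1$. A dirty
node has $s_v\ge3\lambda_v$, so it does not block its own ceiling.

\subsection{Data structures.}
\label{sec:ds}

Only $L=O(\log(mCf/\eta))$ scales ever occur (Claim~\ref{cl:range}). We store the
following.
\begin{enumerate}
\item For each node $v$: the values $W_v$ and $\lambda_v$, and the largest scale not
exceeding $\delta c_v$.
\item For each node $v$ and each scale: a list of the edges of that weight at $v$, and a
list of those among them that $v$ owns. Two $L$-bit vectors at $v$ record which of
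these lists are nonempty.
\item For each scale: a list of the dirty nodes with that ceiling. One $L$-bit vector
records which of these lists are nonempty.
\item A list of the nodes in $S$, and the weight and owner of each edge.
\end{enumerate}
All lists are doubly linked and store their lengths. Nodes and edges keep pointers to
their positions in them. Initialisation takes $O(nL)$ time, and the space is $O(nL+fm)$
words.

\section{Four basic subroutines}
\label{sec:sub}

In each lemma of this section we assume that the invariants hold before the call.

\subsection{The subroutine RELAX$(v)$.}

This sets $\lambda_v$ to its exact value.

\begin{lemma}
\label{lm:relax}
RELAX$(v)$ preserves the invariants and does not decrease $\lambda_v$.
\end{lemma}

\begin{proof}
Every edge $e$ owned by $v$ is uncapped, so
$\lambda_v\le\beta w(e)\le\kappa_e\le\delta c_v$.
\end{proof}

\subsection{The subroutine GIVE$(e,u)$.}

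This is called only when $e$ is uncapped and $u$ is an endpoint of $e$ that blocks
$\beta w(e)$. It makes $u$ the owner of $e$ and sets
$\lambda_u\leftarrow\min\{\lambda_u,\beta w(e)\}$. It does not change the ceiling of the
previous owner.

\begin{lemma}
\label{lm:give}
GIVE$(e,u)$ preserves the invariants, and keeps $\lambda_u$ exact if it was exact. After
the call, either (i) $\lambda_u$ is unchanged and equals $w(e)$, or
(ii) $s_u<2\lambda_u$.
\end{lemma}

\begin{proof}
Exactness is immediate. Let $\lambda=\beta w(e)$. If $\lambda_u<\lambda$ before the
call, then $\lambda_u=w(e)$ by Invariant~\ref{inv:ceil}. The invariants are then
preserved and (i) holds. Otherwise \eqref{eq:block} gives $h_u\le\lambda$ and
$s_u<2\lambda$, and the new ceiling is $\lambda\le\kappa_e\le\delta c_u$. The edges that
$u$ already owned weigh at least $\lambda/\beta$, since its old ceiling was at least
$\lambda$. So the invariants are preserved and (ii) holds.
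\end{proof}

\subsection{The subroutine LIFT$(e,\lambda)$.}

This is called only when no slack is negative, $\lambda\le\kappa_e$ is a scale that no
endpoint of $e$ blocks, and $w(e)\le\lambda/\beta$. An edge that is being inserted counts
as having weight $0$, and joins $E$ during the call. The subroutine sets
$w(e)\leftarrow\lambda$. If $e$ becomes capped, it loses its owner. No ceiling changes.

\begin{lemma}
\label{lm:lift}
LIFT$(e,\lambda)$ preserves the invariants. For each endpoint $u$ of $e$, either
(i) $h_u$ is unchanged and $s_u$ drops by at most $h_u/\beta$, or (ii) $s_u\ge h_u$ after
the call.
\end{lemma}

\begin{proof}
Since $u$ does not block $\lambda$, we have $\lambda\le\lambda_u$. So
Invariants~\ref{inv:edge} and~\ref{inv:ceil} are preserved. The slack of $u$ drops by at
most $\lambda$. If $h_u\ge\beta\lambda$ before the call, then (i) holds. Otherwise
$h_u\le\lambda$, and \eqref{eq:block} gives $s_u\ge2\lambda$. Then $s_u\ge\lambda=h_u$
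after the call. Invariant~\ref{inv:slack} follows in both cases.
\end{proof}

\subsection{The subroutine CUT$(u)$.}

This is called only when $s_u<0$. See Figure~\ref{fig:cut}.

\begin{figure}[htbp]
\centering
\fbox{\begin{minipage}{5.5in}
\begin{tabbing}
01. \ \= $h\leftarrow h_u$. Pick an edge $g$ at $u$ with $w(g)=h$.\\
02. \> $w(g)\leftarrow h/\beta$\\
03. \> Make $u$ the owner of $g$, and set $\lambda_u\leftarrow h$.\\
04. \> \textsc{If} $g$ had an owner before step (03), call RELAX on that node.
\end{tabbing}
\end{minipage}}
\caption{CUT$(u)$.}
\label{fig:cut}
\end{figure}

\begin{lemma}
\label{lm:cut}
CUT$(u)$ preserves the invariants, keeps exact ceilings exact, and decreases no slack.
After the call $h/2\le s_u<h$. For each endpoint $z$ of $g$, either $h_z$ is unchanged or
$s_z\ge h_z/2$ after the call.
\end{lemma}

\begin{proof}
Step (02) adds $h-h/\beta$ to the slack of each endpoint $z$ of $g$. If $h_z>h$ before
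the step, then $h_z$ does not change. Otherwise $h_z=h$, as is the case for $z=u$. Then
Invariant~\ref{inv:slack} shows that the new slack is at least $h-2h/\beta\ge h/2$, while
the new $h_z$ is at most $h$. So Invariant~\ref{inv:slack} is preserved. Since $s_u$ was
negative, it is now less than $h$.

The old ceiling of $u$ was at least $h$. So every edge that $u$ owns after step (03)
weighs at least $h/\beta$, with equality for $g$. Also $h_u\le h\le\delta c_u$. Hence the
new ceiling of $u$ is exact and satisfies Invariant~\ref{inv:ceil}. The only other node
whose owned edges change is the previous owner of $g$, which step (04) handles.
Invariant~\ref{inv:edge} holds because $g$ is now uncapped.
\end{proof}

\section{The subroutine FIX-NODE$(v)$}
\label{sec:fix}

This is called on a dirty node $v$ in a settled state. It makes one attempt to lift a
lightest edge owned by $v$. See Figure~\ref{fig:fix}. The node $v$ may still be dirty
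afterwards.

\begin{figure}[htbp]
\centering
\fbox{\begin{minipage}{5.5in}
\begin{tabbing}
01. \ \= $\lambda\leftarrow\lambda_v$. Pick an edge $e$ owned by $v$ with
$w(e)=\lambda/\beta$.\\
02. \> \textsc{If} some endpoint $u$ of $e$ blocks $\lambda$: GIVE$(e,u)$
\quad // a \emph{failure}\\
03. \> \textsc{Else}: LIFT$(e,\lambda)$ \quad // a \emph{success}\\
04. \> RELAX$(v)$\\
05. \> \textsc{For} each endpoint $u$ of $e$ in turn: \textsc{If} $s_u<0$, call CUT$(u)$.
\end{tabbing}
\end{minipage}}
\caption{FIX-NODE$(v)$.}
\label{fig:fix}
\end{figure}

\begin{lemma}
\label{lm:fix}
The state is settled at the end of FIX-NODE$(v)$.
\end{lemma}

\begin{proof}
The edge $e$ exists because $\lambda_v$ is finite and exact. It is uncapped, so
$\lambda\le\kappa_e$. Hence the call in step (02) or (03) meets its requirements. In
step (02) we have $u\ne v$, because $v$ is dirty. By Lemmas~\ref{lm:give}
and~\ref{lm:lift}, after step (03) the invariants hold and only $\lambda_v$ can be
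inexact. Step (04) corrects it. Only endpoints of $e$ can have negative slack. By
Lemma~\ref{lm:cut}, none has after step (05). Every uncapped edge has an owner
throughout.
\end{proof}

\section{Handling an edge update}
\label{sec:update}

\paragraph{Insertion of an edge $e$.} Let $\lambda$ be the largest scale not exceeding
$\min\{\kappa_e,\min_{u\in e}t_u\}$. We call LIFT$(e,\lambda)$. If $\lambda<\kappa_e$,
then some endpoint $u$ blocked $\beta\lambda$ before this call. By \eqref{eq:block} it
still does, since $\lambda_u$ is unchanged, $s_u$ has dropped, and the new edge weighs
only $\lambda$. In this case we call GIVE$(e,u)$. In either case we then execute step
(05) of Figure~\ref{fig:fix}. Finally we call REPAIR (Figure~\ref{fig:repair}).

\paragraph{Deletion of an edge $e$.} We remove $e$, call RELAX on its owner if it had
one, and call REPAIR.

\begin{figure}[htbp]
\centering
\fbox{\begin{minipage}{5.5in}
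\begin{tabbing}
01. \ \= $r\leftarrow3f$\\
02. \> \textsc{While} $r>0$ and some node is dirty:\\
03. \> \qquad \= Let $v$ be a dirty node with the largest ceiling.\\
04. \> \> FIX-NODE$(v)$\\
05. \> \> Decrease $r$ by $1/2$ after a success, and by $\eta/\beta$ after a failure.
\end{tabbing}
\end{minipage}}
\caption{REPAIR.}
\label{fig:repair}
\end{figure}

\paragraph{Analysis.} The initial state is settled. If an update begins in a settled
state, then the lemmas of Section~\ref{sec:sub} show that REPAIR begins in one. By
Lemma~\ref{lm:fix}, it also ends in one. So conditions (1) and (2) of
Definition~\ref{def:tight} hold after every update, even though dirty nodes may remain.
Theorem~\ref{th:main} now follows from the next two theorems.

\begin{theorem}
\label{th:tight}
Condition (3) of Definition~\ref{def:tight} holds after every update.
\end{theorem}

\begin{theorem}
\label{th:time}
Every update takes $O(f^4/\eta)$ time and changes $O(f^2)$ weights.
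\end{theorem}

\section{Proof of Theorem~\ref{th:tight}}
\label{sec:tight}

The \emph{pressure} of a node $v$ measures how close it is to making a cut. It is
\[
P_v=\Bigl(1-\frac{2s_v}{h_v}\Bigr)^+ ,
\]
with $P_v=0$ if $v$ is isolated. Invariant~\ref{inv:slack} gives $P_v\le2$. For every
real $\theta\ge0$, let
\begin{align*}
A_v(\theta)&=D_v\cdot\min(\theta,\lambda_v),\\
B_v(\theta)&=3f\,P_v\cdot\min(\theta,h_v),\\
Q_v(\theta)&=16f\,(W_v/c_v)\cdot\min(\theta,\delta c_v),
\end{align*}
and define the potential
\[
\Phi(\theta)=\sum_{v\in V}\bigl(A_v(\theta)+B_v(\theta)-Q_v(\theta)\bigr).
\]
The algorithm does not compute these quantities. We will prove the following lemma.

\begin{lemma}
\label{lm:phi}
After every update, $\Phi(\theta)\le0$ for all $\theta\ge0$.
\end{lemma}

To deduce Theorem~\ref{th:tight}, take $\theta=C$. Every $v\in S$ has
$\lambda_v\le\delta c_v\le C$, so the lemma gives
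$\sum_{v\in S}D_v\lambda_v\le16f\delta\,T=\eta T$. By \eqref{eq:debt}, each $v\in S$
satisfies
\[
s_v\le(D_v+2)\lambda_v+\eta F_v\le D_v\lambda_v+2\delta(W_v+s_v)+\eta W_v .
\]
Summing over $S$ gives $(1-2\delta)\sum_{v\in S}s_v\le(2\eta+2\delta)T$. Since
$\delta\le\eta/32\le1/128$, we get $\sum_{v\in S}s_v\le3\eta T$.

It remains to prove Lemma~\ref{lm:phi}.

\subsection{The effect of the basic subroutines.}

In this subsection $\theta\ge0$ is arbitrary, and we omit it from the notation.

\begin{claim}
\label{cl:relax}
RELAX$(v)$ does not increase $\Phi$.
\end{claim}

\begin{proof}
Only $A_v$ can change. It becomes zero if the new ceiling is $\infty$. For a finite
ceiling,
\[
A_v=(\sigma_v-2\lambda_v)^+\cdot\min(\theta/\lambda_v,1).
\]
The call does not decrease $\lambda_v$. So it does not decrease $F_v$, and does not
increase $\sigma_v$. Hence neither factor increases.
\end{proof}

\begin{claim}
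\label{cl:give}
GIVE$(e,u)$ increases no debt and no ceiling, and changes no term $B_z$ or $Q_z$. In
particular it does not increase $\Phi$.
\end{claim}

\begin{proof}
No weight changes. In case (i) of Lemma~\ref{lm:give}, the edge $e$ counts towards $F_u$
neither before nor after the call, so $D_u$ is unchanged. In case (ii) we end with
$\sigma_u\le s_u<2\lambda_u$, so $D_u=0$. The previous owner $z$ of $e$, if any, keeps its
ceiling, and $F_z$ cannot decrease. No other node is affected.
\end{proof}

\begin{claim}
\label{cl:lift}
LIFT$(e,\lambda)$ decreases $\sigma_u$ by at least $(1-2/\beta)\lambda$ for each endpoint
$u$ of $e$. It increases no debt, decreases no term $Q_z$, and increases $\sum_zB_z$ by at
most $3\theta/8$.
\end{claim}

\begin{proof}
Only the endpoints of $e$ are affected, their loads grow, and their ceilings stay the
same. Let $w\le\lambda/\beta$ be the old weight of $e$. For an endpoint $u$, the slack
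drops by $\lambda-w$ and $F_u$ drops by at most $w$. So $\sigma_u$ drops by at least
$\lambda-2w$.

In case (i) of Lemma~\ref{lm:lift}, $h_u$ is unchanged and $P_u$ grows by at most
$2/\beta$. In case (ii) we end with $P_u=0$. So $\sum_zB_z$ grows by at most
$f\cdot3f\cdot(2/\beta)\cdot\theta$, which is at most $3\theta/8$ by \eqref{eq:param}.
\end{proof}

\begin{claim}
\label{cl:reduce}
Suppose that the invariants hold, and let $z$ be an endpoint of an edge of weight $h$. If
we delete this edge or reduce its weight, and change nothing else, then $A_z-Q_z$ grows by
at most $3\min(\theta,h)$.
\end{claim}

\begin{proof}
The slack of $z$ grows by at most $h$, and $F_z$ drops by at most $h$. So $\sigma_z$ grows
by at most $2h$. If $\lambda_z=\infty$, then $A_z$ stays zero. Otherwise, as
$h\le\lambda_z$, it grows by at most
\[
(2h/\lambda_z)\min(\theta,\lambda_z)\le2\min(\theta,h).
\]
As $h\le\delta c_z$, the term $Q_z$ drops by at most
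\[
16f\,(h/c_z)\min(\theta,\delta c_z)\le16f\delta\min(\theta,h)\le\min(\theta,h).
\qedhere
\]
\end{proof}

\begin{claim}
\label{cl:cut}
CUT$(u)$ does not increase $\Phi$.
\end{claim}

\begin{proof}
Consider step (02) of Figure~\ref{fig:cut}. By Claim~\ref{cl:reduce}, it increases
$\sum_z(A_z-Q_z)$ by at most $3f\min(\theta,h)$. Before the step $s_u<0$, so $P_u>1$ and
$B_u\ge3f\min(\theta,h)$. After the step $P_u=0$, by Lemma~\ref{lm:cut}. By the same
lemma, every other endpoint $z$ of $g$ either ends with $P_z=0$, or keeps $h_z$ while its
slack grows. So $B_z$ does not increase, and the drop in $B_u$ pays for the whole step.

After step (03) we have $\sigma_u\le s_u<h=\lambda_u$, so $A_u=0$. If $g$ had an owner
$z\ne u$, this step does not decrease $F_z$. It affects no other term. Step (04) is covered
by Claim~\ref{cl:relax}.
\end{proof}

\begin{claim}
\label{cl:update}
Between the start of an update and the call to REPAIR, $\Phi$ grows by at most $3f\theta$.
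\end{claim}

\begin{proof}
For an insertion, Claims~\ref{cl:give}, \ref{cl:lift} and~\ref{cl:cut} bound the growth by
$3\theta/8$. When an edge is removed, each endpoint $z$ has nonnegative slack, this slack
grows, and $h_z$ does not grow. So $B_z$ does not grow. Claims~\ref{cl:reduce}
and~\ref{cl:relax} now give the bound $3f\theta$.
\end{proof}

\subsection{Thresholds above all dirty nodes.}

A call to FIX-NODE$(v)$ will make direct progress for the thresholds $\theta\le\lambda_v$.
The next claim transfers this progress to the larger thresholds. It does not need the
ceilings to be exact or the slacks to be nonnegative.

\begin{claim}
\label{cl:mono}
Let $\lambda\ge0$. Suppose that the invariants hold and that no dirty node has a ceiling
larger than $\lambda$. Then $\Phi(\theta)\le\Phi(\lambda)$ for all $\theta\ge\lambda$.
\end{claim}

\begin{proof}
Fix a node $v$. The function $A_v+B_v-Q_v$ is continuous and piecewise linear in $\theta$.
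It suffices to show that its slope is at most zero at every $\theta>\lambda$ other than
$\lambda_v$, $h_v$ and $\delta c_v$. Since $Q_v$ is nondecreasing, we may assume that $A_v$
or $B_v$ has positive slope at $\theta$.

If $A_v$ has positive slope, then $\lambda<\theta<\lambda_v\le\delta c_v$. So $v$ is not
dirty, and this slope is $D_v<1$. Moreover
\[
c_v-W_v=\sigma_v+\eta F_v<3\delta c_v+\eta W_v ,
\]
which gives $W_v\ge c_v/2$.

If $B_v$ has positive slope, then $\theta<h_v\le\delta c_v$ and $P_v>0$. This slope is
$3fP_v\le6f$. Moreover $s_v<h_v/2\le\delta c_v$, which again gives $W_v\ge c_v/2$.

Thus $A_v+B_v$ has slope at most $1+6f$. In both cases $\theta<\delta c_v$ and
$W_v\ge c_v/2$, so $Q_v$ has slope $16fW_v/c_v\ge8f$.
\end{proof}

\subsection{Proof of Lemma~\ref{lm:phi}.}

We use induction on the number of updates. Initially $\Phi$ is identically zero. Consider
an update that starts with $\Phi(\theta)\le0$ for all $\theta$. We claim that each time
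step (02) of Figure~\ref{fig:repair} is reached,
\begin{equation}
\label{eq:loop}
\Phi(\theta)\le r^+\,\theta\qquad\text{for all }\theta\ge0 .
\end{equation}
The first time, $r=3f$ and this follows from Claim~\ref{cl:update}.

Consider an iteration that starts with \eqref{eq:loop} and $r>0$. Let $v$ be the chosen
node, let $\lambda=\lambda_v$, and let $\gamma\in\{1/2,\eta/\beta\}$ be the amount by which
the iteration decreases $r$. Let $\Phi'$ be the potential \emph{just before step (04)} of
Figure~\ref{fig:fix}. Up to that moment the ceiling of $v$ is still $\lambda$, so
$A_v(\theta)=D_v\theta$ for $\theta\le\lambda$. Recall that $D_v\ge1$ at the start of the
iteration. Fix $\theta\le\lambda$.

\paragraph{Case 1.} The call is a failure. The edge $e$ weighs $\lambda/\beta<\lambda$ and
is no longer owned by $v$. So $F_v$ has grown by $\lambda/\beta$, and $D_v$ has dropped by
$\eta/\beta$. By Claim~\ref{cl:give},
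$\Phi'(\theta)\le\Phi(\theta)-(\eta/\beta)\theta$.

\paragraph{Case 2.} The call is a success. By Claim~\ref{cl:lift}, $D_v$ has dropped by at
least $1-2/\beta$, and
\[
\Phi'(\theta)\le\Phi(\theta)-(1-2/\beta)\theta+3\theta/8\le\Phi(\theta)-\theta/2 .
\]

In both cases $\Phi'(\theta)\le(r-\gamma)\theta$ for all $\theta\le\lambda$. Now let
$\theta>\lambda$. By the choice of $v$, no dirty node had a ceiling larger than $\lambda$
at the start of the iteration. This is still true just before step (04), since GIVE and
LIFT increase no debt and no ceiling. Claim~\ref{cl:mono} therefore gives
\[
\Phi'(\theta)\le\Phi'(\lambda)\le(r-\gamma)\lambda\le(r-\gamma)^+\,\theta .
\]
By Claims~\ref{cl:relax} and~\ref{cl:cut}, steps (04) and (05) of Figure~\ref{fig:fix} do
not increase the potential at any threshold. So \eqref{eq:loop} holds after the iteration.

If the loop ends with $r\le0$, then \eqref{eq:loop} is the statement of the lemma.
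Otherwise no node is dirty, and Claim~\ref{cl:mono} with $\lambda=0$ gives
$\Phi(\theta)\le\Phi(0)=0$. \qed

\section{Proof of Theorem~\ref{th:time}}
\label{sec:time}

Let $w_0$ be the largest scale not exceeding $\min\{\delta,1/(2\beta m)\}$.

\begin{claim}
\label{cl:range}
All weights and all finite ceilings lie in $[w_0,C]$.
\end{claim}

\begin{proof}
The upper bound follows from the invariants. A finite ceiling is only ever changed to
$\beta$ times a weight, so it suffices to bound the weights from below. We use induction on
time. A weight decreases only in CUT$(u)$. There $mh_u\ge W_u>c_u\ge1$, so the new weight
exceeds $1/(\beta m)$.

Now consider the insertion of an edge $e$, and let $u$ be an endpoint. The ceiling of $u$ is
exact, so $\lambda_u\ge w_0$. Since $mh_u+s_u\ge c_u\ge1$, we have $h_u\ge1/(2m)$ or
$s_u\ge1/2$. So $t_u\ge w_0$ by \eqref{eq:tol}. Also $\kappa_e\ge w_0$. Hence $e$ receives
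weight at least $w_0$.
\end{proof}

So there are $L=O(\log(mCf/\eta))$ scales in use, and each bit vector of
Section~\ref{sec:ds} fits in $O(1)$ words. Every load, slack, discounted slack and tolerance
is an integer multiple of $\eta w_0$ of absolute value $O(C)$, and also fits in $O(1)$
words. The highest and the lowest set bit of a word can be found in constant
time~\cite{FW93}. In constant time we can therefore find a heaviest edge at a node, a
lightest edge owned by a node, a dirty node with the largest ceiling, and the largest scale
not exceeding a given tolerance.

Suppose that $\lambda_v$ is finite. Let $a$ be the number of edges at $v$ of weight
$\lambda_v$, and let $b$ be the number of edges of weight $\lambda_v/\beta$ owned by $v$.
Both are stored list lengths. By Invariant~\ref{inv:ceil},
\[
F_v=W_v-a\lambda_v-b\lambda_v/\beta .
\]
So we can test in constant time whether $v$ is dirty. Each basic subroutine, and the removal
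of an edge, affects at most $f$ nodes. We update their lists, their membership in $S$ and
their place among the dirty nodes in $O(f)$ time in total.

A failure of FIX-NODE changes no weight and makes no cut, so it takes $O(f)$ time. A success
makes one lift and at most $f$ cuts, so it takes $O(f^2)$ time and changes at most $f+1$
weights. The same bounds hold for the part of an update that precedes REPAIR. Finally,
REPAIR has at most $6f$ successes and at most $3f\beta/\eta=O(f^3/\eta)$ failures. The total
time is $O(f^4/\eta)$, and there are at most $(6f+1)(f+1)$ weight changes. \qed

\section{Proof of Lemma~\ref{lm:round}}
\label{sec:round}

We use the sampling scheme of Arar et al.~\cite{ACCSW18}, and like them we apply Vizing's
theorem. We include an analysis because our owners are nearly full only on average. We need
the following result of Gupta and Peng~\cite{GP13} and Peleg and Solomon~\cite{PS16}:
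\emph{in a dynamic graph whose maximum degree never exceeds $\Delta$, a $(1+\rho)$-approximate
maximum matching can be maintained deterministically in $O(\Delta/\rho^2)$ worst case update
time.} We write $\mu(\cdot)$ for the size of a maximum matching.

\paragraph{The algorithm.} Maintain an $\eta$-tight assignment with unit costs. Let $\kappa$
be the common cap and $d=1/\kappa$. Then $32/\rho^2\le d=O(1/\rho^2)$, and
$\Delta=(1+\rho)d$ is an integer. Whenever an edge is inserted or changes weight, we decide
afresh whether it is \emph{sampled}, with probability $d\,w(e)\le1$. Let $Y_v$ be the number
of sampled edges at $v$. The node $v$ \emph{selects} $\min(Y_v,\Delta)$ of them. When a
selected edge leaves the sample, an unselected one takes its place if there is one.

Let $H_1$ consist of the edges selected by both endpoints, and let $H$ consist of $H_1$ and all
capped edges. The maximum degree of $H$ is at most $\Delta+d$. An update of $G$ changes $O(1)$
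weights, and hence $O(1)$ edges of $H$. We pass the net changes, deletions first, to the
bounded degree algorithm, and output its matching. The update time is $O(\tau+1/\rho^4)$.

\paragraph{Approximation guarantee.} Fix a point in the update sequence. The weights and the set
$S$ do not depend on the random choices. So $Y_v$ is a sum of independent indicators, with mean
$dW_v\le d$ and variance at most $dW_v$. The inequality $(a-b)^+\le a^2/(4b)$ for $b>0$, applied
with $a=Y_v-dW_v$ and $b=\rho d$, gives
\[
\mathbb E\bigl[(Y_v-\Delta)^+\bigr]\le\frac{W_v}{4\rho}.
\]
Hence the expected number of sampled edges outside $H_1$ is at most $T/(4\rho)$, and
\[
\mathbb E\Bigl[\sum_{v\in S}\deg_{H_1}(v)\Bigr]\ge d\sum_{v\in S}W_v-\frac{T}{2\rho}.
\]
By Vizing's theorem, the edges of $H_1$ can be partitioned into $\Delta+1$ matchings. One of them
matches at least $\sum_{v\in S}\deg_{H_1}(v)/(\Delta+1)$ nodes of $S$. Extend it to a maximal
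matching $M$ of $H$, and let $V(M)$ be its set of matched nodes. We have $d/(\Delta+1)\ge1-2\rho$
and $1/(2\rho d)\le\rho$, so
\[
\mathbb E\,|S\cap V(M)|\ge\sum_{v\in S}W_v-3\rho T .
\]
Condition (3) of Definition~\ref{def:tight} gives $|S|\le\sum_{v\in S}W_v+3\rho^2T$. Therefore
$\mathbb E\,|S\setminus V(M)|\le4\rho T$. Also $T=2\sum_ew(e)\le4\mu(G)$, because $G$ has a vertex
cover of size $2\mu(G)$.

The set $S$ covers the uncapped edges and $V(M)$ covers the capped ones. So
$\mu(G)\le2\mu(H)+|S\setminus V(M)|$. Taking expectations,
$\mathbb E[\mu(H)]\ge(1-16\rho)\mu(G)/2$. The output has size at least $\mu(H)/(1+\rho)$, so its
expected size is at least $(1-17\rho)\mu(G)/2$. \qed

\end{document}
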